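\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,indentfirst}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\def\proof{{\bf Proof. }}
\newcommand{\sign}{\mathop{\rm sign}\nolimits}
\newcommand{\Res}{\mathop{\rm Res}\limits}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\cO{{\mathcal O}}
\def\cM{{\mathcal M}}
\allowdisplaybreaks[4]

\title{Linear Independence of Odd Zeta Values\\ in Short Intervals and in Sparse Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

{\flushleft UDC 511.36}

{\it Abstract. }
We bound from below the dimension of the $\Q$-span of the odd zeta values
whose arguments lie in a prescribed union of short intervals.
As a corollary, every interval $[s,s+s^{\theta}]$ with $1/2<\theta\le1$ supplies
$s^{\min(2\theta-1,\,\theta-1/3)-o(1)}$ linearly independent values.
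We also bound the fourth moment of the gaps between irrational values.

\section{Introduction}

Let $\zeta(k)=\sum_{u\ge1}u^{-k}$. For a finite set $W$ of integers greater than $1$, put
$$
m(W)=\dim_{\Q}\Bigl(\Q+\sum_{k\in W,\ k\ {\rm odd}}\Q\,\zeta(k)\Bigr).
$$
One expects that $m(W)-1$ is the number of odd elements of $W$.
Lower bounds are usually obtained from explicit small linear forms in
$1,\zeta(3),\zeta(5),\dots$. Examples are the integrals of
D.V.~Vasilyev \cite{vasilyev}, whose denominators were studied by
S.A.~Zlobin in \cite{zlobin}. These forms involve all the odd zeta values
up to a given weight. Our aim is to estimate $m(W)$ when $W$ is a small set
far from the origin.

For the whole segment $W=[2,s]$, K.~Ball and T.~Rivoal \cite{br} proved that
$m(W)\gg\log s$, and S.~Fischler \cite{fischler} obtained
$m(W)\ge0.21\sqrt{s/\log s}$ for large $s$.
The number of irrational values was estimated in \cite{fsz}, \cite{ly}, \cite{flsz};
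the last of these papers gives $2.78\sqrt{s\log\log s/\log s}$.
The numbers $\zeta(3)$ and $\zeta(5)$ are irrational by the theorems of
R.~Ap\'ery \cite{apery} and A.~Fauzan \cite{fauzan}.
Much less is known away from the origin. W.~Zudilin \cite{zudilin} showed that,
for odd $k$, one of $\zeta(k+2),\zeta(k+4),\dots,\zeta(8k-1)$ is irrational;
see also \cite{distribution}. M.~Davidson \cite{davidson} treated
several particular intervals, such as $[15,41]$.
The general results just quoted need an interval whose length is
at least proportional to its distance from the origin.

Suppose that $W\subset[2,s]$ has $w$ elements and is a union of intervals,
each consisting of at least $L$ consecutive integers. Write $\ell=\log(11s)$.
We show that if $wL^3\ge6000\,s^2\ell$, then
\begin{equation}
\label{main}
m(W)\ge\min\left(\frac{wL}{1000\,s\ell},\
\frac1{75}\Bigl(\frac{w^2L}{s\ell^2}\Bigr)^{1/3}\right).
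\end{equation}
The positions of the intervals are arbitrary. For a single interval
$W=[s,s+s^\theta]$ this gives
\begin{equation}
\label{short}
m(W)\gg\frac{s^{2\theta-1}}{\log s}\quad
\Bigl(\frac12<\theta\le\frac23\Bigr),\qquad
m(W)\gg\frac{s^{\theta-1/3}}{(\log s)^{2/3}}\quad
\Bigl(\frac23<\theta\le1\Bigr).
\end{equation}
As soon as $\theta>5/6$, this exceeds the bound of \cite{fischler} for the
whole segment. Unions of many shorter intervals give information on the sequence
$k_1<k_2<\cdots$ of odd $k\ge3$ with $\zeta(k)\notin\Q$, namely
\begin{equation}
\label{moment}
\sum_{k_{\nu+1}\le s}(k_{\nu+1}-k_\nu)^4\ll s^2\log^2s .
\end{equation}

The proof uses an interpolation determinant in the sense of M.~Laurent \cite{laurent}.
Determinants are also the main tool in \cite{fauzan} and \cite{flsz}.
We take the dilations of the summation variable from \cite{fsz}, \cite{ly},
and the idea of the saving in denominators in Lemma \ref{binomials} from
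\cite{fischler}. Lemma \ref{rank} is a difference analogue of Shidlovsky's lemma;
difference equations are used for related purposes in \cite{flsz} and \cite{li}.

A polynomial factor with many zeros would bring in the zeta values of small
weight, so we do not use one. The large denominators of harmonic sums are removed
instead by linear conditions, which become rows of the determinant.
These conditions are expensive. The gain comes from the fact that one set of them
serves many auxiliary functions at once, and each of these functions makes the
determinant smaller.

Sections \ref{SumsSection}--\ref{RankSection} contain the construction.
Theorem \ref{InequalityTh} in section \ref{DimensionSection} is the general inequality.
Estimate (\ref{main}) is Theorem \ref{UnionTh}, and (\ref{short}), (\ref{moment})
follow from its corollaries.

\section{Two-sided sums}
\label{SumsSection}

For integers $n\ge1$, $d\ge1$, $k\ge2$, consider the meromorphic function
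$$
Z_{d,k}(t)=\sum_{l\le0}\frac1{(dt-l)^k}-\sum_{l\ge3dn}\frac1{(dt-l)^k}.
$$
Its poles are real, and it is holomorphic in the strip $0<\Re t<3n$. Put
$$
G_k(y)=2\sum_{r\ge0,\ k+r\ {\rm odd}}\binom{-k}{r}\zeta(k+r)\,y^r,\qquad |y|<1 .
$$

\begin{lemma}
\label{expansion}
For an integer $j$ with $0<j<3n$ and for $|\varepsilon|<1/d$, we have
\begin{equation}
\label{local}
Z_{d,k}(j+\varepsilon)=G_k(d\varepsilon)-
\sum_{\substack{0<l<3dn\\ l\ne dj}}\frac{\sign(dj-l)}{(dj+d\varepsilon-l)^k}.
\end{equation}
Moreover,
\begin{equation}
\label{shift}
Z_{d,k}(t+1)-Z_{d,k}(t)=-\sum_{-d<l\le0}\frac1{(dt-l)^k}
-\sum_{3dn-d\le l<3dn}\frac1{(dt-l)^k}.
\end{equation}
\end{lemma}
\proof
Adding the finite sum in (\ref{local}) to $Z_{d,k}(j+\varepsilon)$ gives
$$
\sum_{u\ne0}\frac{\sign(u)}{(u+d\varepsilon)^{k}} .
$$
Expand it in powers of $\varepsilon$. The sum $\sum_{u\ne0}\sign(u)u^{-k-r}$
equals $2\zeta(k+r)$ for odd $k+r$ and vanishes for even $k+r$.
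This proves (\ref{local}). Formula (\ref{shift}) follows by shifting $l$ by $d$.

\begin{lemma}
\label{functions}
Let $t_0$ be a non-real number, and let $c_0$, $c_{d,k}$ be finitely many
functions from $\C(t)$. Suppose that
\begin{equation}
\label{relation}
\sum_{d,k}c_{d,k}(t)Z_{d,k}(t)=c_0(t)
\end{equation}
for all but finitely many $t\in t_0+\Z$. Then all $c_{d,k}$ are zero.
\end{lemma}
\proof
Otherwise take such a relation with the least positive number of nonzero
$c_{d,k}$, and divide it by one of them. Subtract it from the same relation
at $t+1$ and use (\ref{shift}). We get a relation of type (\ref{relation})
with coefficients $c_{d,k}(t+1)-c_{d,k}(t)$. It has fewer terms, so these
coefficients vanish. Hence all $c_{d,k}$ are constants, and
$$
c_0(t+1)-c_0(t)=\sum_{d,k}c_{d,k}\bigl(Z_{d,k}(t+1)-Z_{d,k}(t)\bigr)
$$
is an identity between rational functions.

Choose $(d,k)$ with $c_{d,k}\ne0$ and $d$ maximal. In the partial fraction
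expansion of each side, add up the coefficients of $(t-\theta)^{-k}$ over all
$\theta\in1/d+\Z$. On the left we get $0$. The terms with $d'<d$ have no poles
in $1/d+\Z$, so by (\ref{shift}) we get $-2d^{-k}c_{d,k}$ on the right.
This is a contradiction.

\section{The linear forms and their denominators}
\label{FormsSection}

Let $D_K$ denote the least common multiple of $1,2,\dots,K$, and let $[R]_+$ denote
the polynomial part of a rational function $R$. For a fixed integer $s\ge2$, put
$$
\Delta_K=\gcd(D_K^s,\,K!).
$$

\begin{lemma}
\label{binomials}
Let $0\le\nu<K$, let $l$, $x_0$ be integers with $|l|,|x_0|<K$, and let
$k,r\ge0$, $k+r\le s$. Denote by $\gamma$ the coefficient of $(x-x_0)^r$ in the
polynomial $\bigl[\binom x\nu(x-l)^{-k}\bigr]_+$. Then
$$
\Delta_K\gamma\in\Z,\qquad |\gamma|\le K4^K .
$$
In addition, $\log\Delta_K\le(1+\log s+o(1))K$ as $K\to\infty$.
\end{lemma}
\proof
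Write $\partial_lT=(T(x)-T(l))/(x-l)$. Then $\gamma$ is the value of
$\partial_{x_0}^r\partial_l^k\binom x\nu$ at $x_0$.
If $T$ is integer-valued and $\deg T\le K$, then $D_K\partial_lT$ takes integer
values at $l+1,\dots,l+K$. Its degree is less than $K$, so it is integer-valued
(this is the argument of \cite[Lemma 2]{zlobin}). Thus $D_K^s\gamma\in\Z$.
The operators $\partial_l$ also preserve $\Z[x]$, so $K!\,\gamma\in\Z$.
This proves the inclusion.

We have $|\binom x\nu|\le\binom{K+\nu}{\nu}\le4^K$ for $|x|\le K$. The bound for
$|\gamma|$ therefore follows from
$$
\gamma=\frac1{2\pi\sqrt{-1}}\int_{|x|=K}\binom x\nu
\frac{dx}{(x-l)^k(x-x_0)^{r+1}} .
$$

Finally, use $D_K^s$ for the primes $p\le K/s$ and $K!$ for the other primes.
By the prime number theorem,
\begin{align*}
\log\Delta_K&\le s\sum_{p\le K/s}\Bigl\lfloor\frac{\log K}{\log p}\Bigr\rfloor\log p
+K\sum_{K/s<p\le K}\frac{\log p}{p-1}\\
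&=K+K\log s+o(K).
\end{align*}
The lemma is proved.

\medskip
We now fix the following data: a set of integers $W\subset[2,s]$, positive
integers $h$ and $q$, a nonempty set of integers $A$, and a set $P$ of nonnegative
integers containing $0$. We assume that
\begin{equation}
\label{support}
i-p+r\in W\qquad\mbox{for all } i\in A,\ p\in P,\ 0\le r<h .
\end{equation}
In particular, $A\subset[2,s]$. Put
$$
a=|A|,\qquad b=|P|,\qquad m=m(W),\qquad \rho=3(sq^2+mbh).
$$
The integer $n$ will tend to infinity. Until the end of the proof of
Theorem \ref{InequalityTh}, constants may depend on the fixed data,
but not on $n$. Put
\begin{equation}
\label{degree}
K=\Bigl\lceil\frac{\rho n}{aq}\Bigr\rceil .
\end{equation}
Since $a\le s$, we have $K\ge3qn$. Unless otherwise stated, the indices run over
$$
1\le d\le q,\qquad i\in A,\qquad p\in P,\qquad n<j\le2n,\qquad 0\le r<h .
$$

Choose a basis $\xi_0=1,\xi_1,\dots,\xi_{m-1}$ of the space in the definition of
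$m(W)$. By (\ref{support}), for $k=i-p$ there are polynomials
$G_{k,\mu}\in\Q[y]$, independent of $n$, such that
\begin{equation}
\label{basis}
G_k(y)=\sum_{\mu=0}^{m-1}\xi_\mu G_{k,\mu}(y)+O(y^h).
\end{equation}

Let $E$ be the space of all families of polynomials $U_{d,i}$, $V_p$ of degree
less than $K$. As a basis of $E$ we take the families in which one polynomial
equals $\binom x\nu$, $0\le\nu<K$, and the others are zero.
The {\it coefficients} of a linear form on $E$ are its values on this basis.
To each element of $E$ we attach the $b$ functions
$$
\Phi_p(t)=V_p(t)+\sum_{d,i}U_{d,i}(dt)\,Z_{d,i-p}(t).
$$

Let $[\varepsilon^r]$ denote the coefficient of $\varepsilon^r$ in a Laurent
expansion. For $0<l<3dn$, $1\le\sigma\le s$ and $0\le\mu<m$, define linear
forms on $E$ by
\begin{align*}
R_{d,l,\sigma}&=[\varepsilon^{-\sigma}]\sum_iU_{d,i}(l+\varepsilon)\,\varepsilon^{-i},\\
T^{\mu}_{p,j,r}&=[\varepsilon^r]\sum_{d,i}U_{d,i}(dj+d\varepsilon)\,
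G_{i-p,\mu}(d\varepsilon),\\
S_{p,j,r}&=[\varepsilon^r]\,\Phi_p(j+\varepsilon).
\end{align*}
We call the forms $R_{d,l,\sigma}$, and the forms $T^\mu_{p,j,r}$ with $\mu\ge1$,
{\it auxiliary}. Their number is at most $3sq^2n+(m-1)bhn$.

\begin{lemma}
\label{rational}
There are linear forms $S^*_{p,j,r}$ on $E$ with the following properties.

a) The difference $S_{p,j,r}-S^*_{p,j,r}$ is a real linear combination of
auxiliary forms.

b) The coefficients of the forms $S^*_{p,j,r}$ and of the auxiliary forms are
rational numbers of absolute value at most $n^{O(1)}4^K$. Their denominators divide
$c\Delta_K$, where the positive integer $c$ does not depend on $n$.
\end{lemma}
\proof
Put
$$
Y_{d,l,p}(x)=\Bigl[\sum_iU_{d,i}(x)(x-l)^{p-i}\Bigr]_+ .
$$
Since $p\ge0$, we have
\begin{equation}
\label{principal}
\sum_iU_{d,i}(x)(x-l)^{p-i}=Y_{d,l,p}(x)+
\sum_{p<\sigma\le s}R_{d,l,\sigma}\,(x-l)^{p-\sigma}.
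\end{equation}
Note that the same forms $R_{d,l,\sigma}$ occur for all $p$. Define
$$
S^*_{p,j,r}=T^0_{p,j,r}+[\varepsilon^r]\Bigl(V_p(j+\varepsilon)-
\sum_d\sum_{\substack{0<l<3dn\\ l\ne dj}}\sign(dj-l)\,Y_{d,l,p}(dj+d\varepsilon)\Bigr).
$$
By (\ref{local}), (\ref{basis}) and (\ref{principal}), the difference
$S_{p,j,r}-S^*_{p,j,r}$ is the sum of $\sum_{\mu\ge1}\xi_\mu T^\mu_{p,j,r}$ and a
rational combination of the forms $R_{d,l,\sigma}$. This is a).

Let $c$ be a common denominator of the coefficients of all $G_{i-p,\mu}$.
Each number mentioned in b) is a sum of $O(n)$ numbers $\gamma$ from
Lemma \ref{binomials}, multiplied by bounded elements of $c^{-1}\Z$.
The lemma applies because $i-p+r\le s$ and all the points $l$, $dj$, $j$
lie in $(0,K)$. This gives b).

\section{Independence of the linear forms}
\label{RankSection}

Recall the criterion of Casorati. Let $f_1,\dots,f_\tau$ be meromorphic on $\C$,
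and suppose that
$$
\det\bigl(f_\nu(t+\kappa)\bigr)_{0\le\kappa<\tau,\ 1\le\nu\le\tau}\equiv0 .
$$
Then $f_1,\dots,f_\tau$ are linearly dependent over the field of $1$-periodic
meromorphic functions. Indeed, consider the first row that depends on the preceding
ones over the field of meromorphic functions. It shows that the row space is stable
under $t\mapsto t+1$. The kernel of the matrix is then stable too, so its reduced
echelon basis consists of periodic vectors.

\begin{lemma}
\label{rank}
For all large $n$, the $bhn$ forms $S_{p,j,r}$ are linearly independent over $\C$
modulo the span of the auxiliary forms.
\end{lemma}
\proof
We first write the auxiliary forms as residues. Introduce the vectors
$$
\vec U(t)=\bigl(U_{d,i}(dt)\bigr)_{d,i},\qquad
\vec Z_p(t)=\bigl(Z_{d,i-p}(t)\bigr)_{d,i}
$$
with $aq$ components. A dot will denote the standard bilinear product.
For real $\theta$, let $\cO_\theta$ be the ring of holomorphic germs at $\theta$.
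Let $\cM_\theta$ be the $\cO_\theta$-module generated by $\cO_\theta^{aq}$ and the
following vectors:

(i) for each $d$ with $d\theta\in\Z$, the vector with components
$(dt-d\theta)^{-i}$ at the places $(d,i)$, $i\in A$, and zeros elsewhere;

(ii) if $\theta\in\Z$, the vectors
$(t-\theta)^{-h}\bigl(G_{i-p,\mu}(dt-d\theta)\bigr)_{d,i}$ for $p\in P$ and
$1\le\mu<m$.

\noindent
The shift of the variable by $1$ identifies $\cM_{\theta+1}$ with $\cM_\theta$.
Also,
\begin{equation}
\label{length}
\dim_\C\cM_\theta/\cO_\theta^{aq}\le
s\cdot\#\{d:\ d\theta\in\Z\}+(m-1)bh\,\delta_\theta,
\end{equation}
where $\delta_\theta=1$ for $\theta\in\Z$ and $\delta_\theta=0$ otherwise.
Every auxiliary form is equal to $\Res_{t=\theta}\vec v\cdot\vec U$ for some
$\theta\in(0,3n)$ and $\vec v\in\cM_\theta$. For $R_{d,l,\sigma}$ we take
$\theta=l/d$ and a multiple of the vector (i). For $T^\mu_{p,j,r}$ we take
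$\theta=j$ and a multiple of the vector (ii).

Suppose that $\sum f_{p,j,r}S_{p,j,r}$ lies in the span of the auxiliary forms, where
the numbers $f_{p,j,r}$ are not all zero. Put
$$
F_p(t)=\sum_{j,r}\frac{f_{p,j,r}}{(t-j)^{r+1}} .
$$
Then there are $\vec v_\theta\in\cM_\theta$, only finitely many of them nonzero,
such that
\begin{equation}
\label{residues}
\sum_{0<\theta<3n}\Res_{t=\theta}
\Bigl(\Bigl(\vec v_\theta+\sum_pF_p\vec Z_p\Bigr)\cdot\vec U+\sum_pF_pV_p\Bigr)=0
\end{equation}
identically on $E$. Let $\vec\omega(t)$ be the sum, over $\theta\in(0,3n)$, of the
principal parts of $\vec v_\theta+\sum_pF_p\vec Z_p$ at $\theta$.
It is a vector of rational functions vanishing at infinity.
The components of $\vec U$ and the $V_p$ are arbitrary polynomials of degree less
than $K$. Hence (\ref{residues}) means that
\begin{equation}
\label{decay}
\vec\omega(t)=O(t^{-K-1}),\qquad F_p(t)=O(t^{-K-1}),\qquad t\to\infty .
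\end{equation}

Put
$$
\vec u=\vec\omega-\sum_pF_p\vec Z_p .
$$
The germ of $\vec u$ at each $\theta\in(0,3n)$ belongs to $\cM_\theta$.
Choose a basis $F_{p_1},\dots,F_{p_\beta}$ of the $\C$-span of the functions $F_p$;
here $1\le\beta\le b$. Let $\tau=aq+\beta$, and let $C(t)$ be the determinant with rows
\begin{equation}
\label{rows}
\bigl(\vec u(t+\kappa),\,F_{p_1}(t+\kappa),\dots,F_{p_\beta}(t+\kappa)\bigr),
\qquad 0\le\kappa<\tau .
\end{equation}

We claim that $C\not\equiv0$. Otherwise the $\tau$ functions in the first row satisfy a
nontrivial linear relation with periodic coefficients. Choose a non-real $t_0$ at which
these coefficients are finite and not all zero. We obtain constants $x_{d,i}$, $y_\nu$,
not all zero, such that
$$
\vec x\cdot\vec u(t)+\sum_\nu y_\nu F_{p_\nu}(t)=0,\qquad t\in t_0+\Z .
$$
The rational functions $F_{p_\nu}$ are linearly independent, so $\vec x\ne0$.
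This equality is a relation of type (\ref{relation}) with
$c_{d,k}=\sum_{i-p=k}x_{d,i}F_p$. Choose $x_{d,i}\ne0$ with $i$ maximal, and
$F_p\ne0$ with $p$ minimal. Then $c_{d,i-p}=x_{d,i}F_p\ne0$, contrary to
Lemma \ref{functions}. The claim follows.

Next we show that $C$ is rational. For each $p$, the column
$(F_p(t+\kappa))_\kappa$ is a combination of the last $\beta$ columns.
So, without changing $C$, we may replace $\vec u(t+\kappa)$ in (\ref{rows}) by
\begin{equation}
\label{newrows}
\vec\omega(t+\kappa)-\sum_pF_p(t+\kappa)\bigl(\vec Z_p(t+\kappa)-\vec Z_p(t)\bigr).
\end{equation}
By (\ref{shift}) and (\ref{decay}), all entries are now rational functions that are
$O(t^{-K-1})$ at infinity. Thus $C$ is a nonzero rational function with at least
$\tau(K+1)$ poles, counted with multiplicity.

Now we bound the number of poles from above. By (\ref{newrows}) and (\ref{shift}),
they lie at points $\theta\in(-\tau,3n)$ such that $d\theta\in\Z$ for some $d\le q$,
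and each has order $O(1)$. So the poles with $\theta\le0$ or
$\theta\ge3n-\tau$ contribute $O(1)$ in total.

For $0<\theta<3n-\tau$ we use the original rows (\ref{rows}).
Since the modules $\cM_\theta$ are invariant under integer shifts,
the germs of all these rows at $\theta$ belong to the same module
$$
\cM'=\cM_\theta\oplus(t-\theta)^{-h\delta_\theta}\cO_\theta^\beta .
$$
It is free of rank $\tau$ over the discrete valuation ring $\cO_\theta$.
By the theorem on elementary divisors, the determinant of any $\tau$ of its elements
has a pole of order at most $\dim_\C\cM'/\cO_\theta^\tau$.
By (\ref{length}), this dimension does not exceed
$s\cdot\#\{d:d\theta\in\Z\}+mbh\,\delta_\theta$. Summing over $\theta$, we get
$$
\tau(K+1)\le3n\Bigl(s\sum_{d=1}^qd+mbh\Bigr)+O(1)\le\rho n+O(1).
$$
But $\tau K\ge aqK+K\ge\rho n+3n$ by (\ref{degree}).
For large $n$ this is a contradiction, and the lemma is proved.

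\section{Estimate of the dimension}
\label{DimensionSection}

\begin{theorem}
\label{InequalityTh}
Let $W\subset[2,s]$ be a set of integers, and let $h\ge1$.
Let $A$ be a set of $a\ge1$ integers, and let $P$ be a set of $b$ nonnegative integers
containing $0$. Suppose that (\ref{support}) holds. Then, for every integer $q\ge1$,
\begin{equation}
\label{inequality}
\bigl(sq^2+m(W)\,bh\bigr)^2\ge\frac{abqh^2}{18\log(11s)} .
\end{equation}
\end{theorem}
\proof
Take $n$ large. Choose a maximal linearly independent family of auxiliary forms, and
add to it all the forms $S^*_{p,j,r}$. We obtain $N\le\rho n$ forms.
By Lemma \ref{rational}\,a) and Lemma \ref{rank}, they are linearly independent.
Hence the matrix of their coefficients has a nonzero minor $\Lambda$ of order $N$.
By Lemma \ref{rational}\,b),
\begin{equation}
\label{lower}
|\Lambda|\ge(c\Delta_K)^{-N}.
\end{equation}

By Lemma \ref{rational}\,a), the minor does not change if each row $S^*_{p,j,r}$ is
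replaced by $S_{p,j,r}$. We estimate it from above in this form.
On the disc $|t-1.5n|\le1.4n$ we have $|dt|\le K$ and $|Z_{d,k}(t)|\le4$.
Write
$$
\Phi_p(t)=\sum_{\nu\ge0}B_{p,\nu}\Bigl(\frac{t-1.5n}{1.4n}\Bigr)^\nu .
$$
The $B_{p,\nu}$ are linear forms on $E$. By Cauchy's inequality, their coefficients
are at most $4^{K+1}$ in absolute value. If $|t-j|=1$ and $n$ is large, then
$$
\Bigl|\frac{t-1.5n}{1.4n}\Bigr|\le\frac{0.5n+1}{1.4n}\le e^{-1}.
$$
Applying Cauchy's inequality again, we find that
$$
S_{p,j,r}=\sum_{\nu\ge0}\alpha_{j,r,\nu}B_{p,\nu},\qquad
|\alpha_{j,r,\nu}|\le e^{-\nu}.
$$

Substitute these absolutely convergent series into the minor, and expand it by
linearity in the rows. For a fixed $p$ there are $M=hn$ rows $S_{p,j,r}$.
A term of the expansion vanishes unless the $M$ indices $\nu$ chosen in these rows
are distinct. We have
$$
\sum_{\nu_1,\dots,\nu_M\ {\rm distinct}}e^{-\nu_1-\dots-\nu_M}
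\le M!\,2^M e^{-M(M-1)/2}.
$$
Each determinant in the expansion is at most $N!\,(n^{O(1)}4^K)^N$ in absolute value.
There are $b$ values of $p$, so
$$
\log|\Lambda|\le NK\log4-\frac{bh^2n^2}2+O(n\log n).
$$

Compare this with (\ref{lower}), and use Lemma \ref{binomials}, equality
(\ref{degree}) and $N\le\rho n$. Dividing by $n^2$ and letting $n\to\infty$, we obtain
$$
\frac{bh^2}2\le\frac{\rho^2}{aq}\,(\log4+1+\log s).
$$
Since $4e<11$ and $\rho=3(sq^2+mbh)$, this gives (\ref{inequality}).

\begin{theorem}
\label{UnionTh}
Let $W\subset[2,s]$ be a union of intervals, each consisting of at least $L$
consecutive integers. Put $w=|W|$ and $\ell=\log(11s)$. If $wL^3\ge6000\,s^2\ell$, then
$$
m(W)\ge\min\left(\frac{wL}{1000\,s\ell},\
\frac1{75}\Bigl(\frac{w^2L}{s\ell^2}\Bigr)^{1/3}\right).
$$
\end{theorem}
\proof
Put $h=\lceil L/3\rceil$. Form $A$ by deleting $h-1$ integers from each end of every
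maximal interval of $W$. Since $2(h-1)<2L/3$, we have $a\ge w/3$.
Condition (\ref{support}) holds for $P=\{0,1,\dots,b-1\}$ whenever $1\le b\le h$. Put
$$
X=\frac{ah}{72\,s\ell}.
$$
The hypothesis gives $h^2X\ge wL^3/(5832\,s\ell)\ge s$.
Inequality (\ref{inequality}) reads
$$
sq^2+mbh\ge2\sqrt{bqhsX}.
$$
Consequently,
\begin{equation}
\label{choice}
m\ge\sqrt{\frac{qsX}{bh}}\qquad\mbox{whenever}\qquad sq^3\le bhX .
\end{equation}

a) Suppose that $hX<s$. Take $q=1$ and $b=\lceil s/(hX)\rceil$.
Then $b\le h$, because $h^2X\ge s$, and $b\le2s/(hX)$. By (\ref{choice}),
$$
m\ge\frac X{\sqrt2}\ge\frac{wL}{648\sqrt2\,s\ell}\ge\frac{wL}{1000\,s\ell}.
$$

b) Suppose that $hX\ge s$. Take $b=1$ and $q=\lfloor(hX/s)^{1/3}\rfloor$,
so that $q\ge\frac12(hX/s)^{1/3}$. By (\ref{choice}),
$$
m\ge\frac1{\sqrt2}\Bigl(\frac{sX^2}h\Bigr)^{1/3}
\ge\frac1{3\sqrt2\cdot72^{2/3}}\Bigl(\frac{w^2L}{s\ell^2}\Bigr)^{1/3}.
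$$
As $3\sqrt2\cdot72^{2/3}<75$, the theorem is proved.

\begin{corollary}
\label{IntervalCor}
For every interval $W\subset[2,s]$ of $L$ consecutive integers,
$$
m(W)\ge\min\left(\frac{L^2}{1000\,s\ell},\ \frac{L}{75\,(s\ell^2)^{1/3}}\right).
$$
\end{corollary}
\proof
If $L^2\le1000\,s\ell$, this follows from $m(W)\ge1$.
Otherwise $L^4\ge6000\,s^2\ell$, and Theorem \ref{UnionTh} applies with $w=L$.

\medskip
Replacing $s$ by $2s$ and taking $W=[s,s+s^\theta]$, we obtain (\ref{short}).

\begin{corollary}
\label{MomentCor}
Let $k_1<k_2<\cdots$ be the odd integers $k\ge3$ for which $\zeta(k)$ is irrational.
Then (\ref{moment}) holds with an absolute implied constant.
\end{corollary}
\proof
All constants in this proof are absolute. Consider the $\nu$ with $k_{\nu+1}\le s$.
Let $I_\nu$ be the set of integers strictly between $k_\nu$ and $k_{\nu+1}$, so that
$k_{\nu+1}-k_\nu\le2|I_\nu|$. Any union $W$ of such sets has $m(W)=1$.
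In particular, Corollary \ref{IntervalCor} gives $|I_\nu|\ll\sqrt{s\ell}$.

Let $W$ be the union of those $I_\nu$ for which $L\le|I_\nu|<2L$, and suppose that it
is nonempty. By Theorem \ref{UnionTh}, one of the estimates
$$
wL^3\ll s^2\ell,\qquad wL\ll s\ell,\qquad w^2L\ll s\ell^2
$$
holds. The third implies the second, because $L\le w$ gives $wL\le(w^2L)^{2/3}$. Hence
$$
\sum_{L\le|I_\nu|<2L}|I_\nu|^4\le8wL^3\ll s^2\ell+s\ell L^2 .
$$
Summing over $L=1,2,4,\dots$ with $L\ll\sqrt{s\ell}$ gives $O(s^2\ell^2)$, as required.

\medskip
{\bf Remark.} These results remain far from the conjecture stated in the introduction.
They do not identify a new irrational value, and they do not give a positive proportion
of independent ones. Indeed, $a,h\le s$, so inequality (\ref{inequality}) cannot yield
a bound of larger order than $s^{2/3}$ for any choice of the parameters.

\end{document}
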